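# Markov diffusions are determined by their Kolmogorov operator and their marginals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathsf L_t$ be a Kolmogorov operator on $\mathbb R^d$ with a bounded, uniformly elliptic, merely measurable diffusion matrix. We prove that every probability solution of the Fokker–Planck equation for which the drift is square integrable is the curve of marginals of *exactly one* Markov solution of the martingale problem. This solution comes from a right process with continuous paths, has the martingale representation property, and is the limit of the diffusions obtained by mollifying the equation. No uniqueness is assumed for the equation or for the martingale problem, and both may fail. Thus the superposition principle is a bijection once it is restricted to Markov processes. In the stationary case it follows that $(\mathsf L,C_c^\infty)$ has exactly one extension generating a contraction semigroup on $L^1$ of the given infinitesimally invariant measure. The exponent $2$ in the condition on the drift is sharp.

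**Mathematics Subject Classification (2020):** 60J60, 60J35, 60J40, 35Q84, 60G44, 47D07.

## 1. Introduction

Since Kolmogorov, a diffusion has had two descriptions. One is a Markov process with continuous paths whose local behaviour is given by an operator
$$\mathsf L_t=\tfrac12\,a(t,x):D^2+b(t,x)\cdot\nabla .$$
The other is a curve of probability measures solving the Fokker–Planck equation $\partial_t\mu_t=\mathsf L_t^*\mu_t$.

For regular coefficients the two descriptions agree because both problems are well posed [23]. For measurable coefficients this argument is lost. Nadirashvili [18] (see also [21]) found a bounded, uniformly elliptic $a$ in dimension $d\ge3$ whose martingale problem has several solutions. Krylov's selection theorem [12] still gives some strong Markov solutions, but it does not allow their marginals to be prescribed.

The superposition principle of Ambrosio, Figalli and Trevisan [1, 9, 24] does prescribe the marginals. It lifts $(\mu_t)$ to a solution of the martingale problem, but says nothing about the Markov property or the uniqueness of the lift. The same is true of Gyöngy's mimicking theorem [10].

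More is known when there is more structure. Markov diffusions with given marginals and square integrable drift were constructed in [5, 6] from a well-posed reference diffusion. In [22, 15] they are obtained from generalized Dirichlet forms, which requires Sobolev regularity of $a$. On the line, Lowther [17] proved that a continuous strong Markov martingale is determined by its marginals. His proof uses the order of $\mathbb R$; see [19] for what changes in higher dimension.

Beznea, Cîmpean and Röckner [3] showed that, once a càdlàg Markov process is attached to an operator on test functions, locality of the operator forces its paths to be continuous. They also stress how hard it is to construct such a process from the operator. Their later work [4], which is the closest to the present one, constructs a right process with the marginals $(\mu_t)$. It assumes that the Fokker–Planck equation has unique solutions among curves dominated by a multiple of $(\mu_t)$, and that the square root of the density is locally in $H^1$.

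This leaves the following problem. *Given only $\mathsf L_t$ and a solution $(\mu_t)$, is there a Markov diffusion behind them, and is there only one?* We answer both questions affirmatively when $a$ is bounded, measurable and uniformly elliptic and $b\in L^2(\mu_t\,dt)$.

The main point is uniqueness, since the same marginals can also have non-Markovian lifts. We show that the functions $\mathbb E[f(X_T)\mid X_t=x]$ of any Markov lift are, in a mean square sense, within $O(\varepsilon)$ of affine functions on parabolic cylinders of size $\varepsilon$. For one particular lift we improve this to $o(\varepsilon)$, by proving that it has the martingale representation property. Together these bounds make a commutator vanish, in the spirit of DiPerna–Lions [8] and Constantin–E–Titi [7], although $a$ is never differentiated. The existence part combines familiar ideas: the mollification of [9, 24], entropy bounds as in [6], and the estimates of Krylov and Safonov [14].

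Section 2 contains the framework and the auxiliary results, and Section 3 the main theorem and its sharpness. Section 4 treats $L^1$-semigroups, mimicking and McKean–Vlasov equations. All proofs are in Section 5, and the Appendix states the classical results that we use.

One limitation should be kept in mind. Uniform ellipticity is used throughout, so degenerate or merely locally elliptic operators are not covered. In this respect our hypotheses are stronger than those of [15, 17].

## 2. The framework and preliminary results

Fix $\lambda\in(0,1]$, and let $\mathbb S_\lambda$ be the set of symmetric $d\times d$ matrices with eigenvalues in $[\lambda,1/\lambda]$. Unless indicated otherwise, constants $c,C$ depend only on $d$ and $\lambda$.

**Solutions and superpositions.** Let $a,b$ be Borel on $[0,\infty)\times\mathbb R^d$. A *solution of the Fokker–Planck equation* is a weakly continuous curve $\mu=(\mu_t)_{t\geq0}$ of probability measures such that
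$$\int\varphi\,d\mu_t=\int\varphi\,d\mu_0+\int_0^t\!\!\int\mathsf L_s\varphi\,d\mu_s\,ds,\qquad\varphi\in C_c^\infty(\mathbb R^d).$$
Our hypothesis is

**(H)** $a$ takes values in $\mathbb S_\lambda$, and $\int_0^T\!\int|b|^2\,d\mu_t\,dt<\infty$ for every $T$.

Let $X$ be the canonical process on $C([0,\infty);\mathbb R^d)$ and $\mathcal F_t=\sigma(X_s:s\le t)$. We write $\mathbb E_t$ for conditional expectation given $\mathcal F_t$. Martingales refer to the usual augmentation of $(\mathcal F_t)$.

**Definition 2.1.** A law $\mathbb P$ *solves the martingale problem* if
$$Y_t:=X_t-X_0-\int_0^tb(s,X_s)\,ds$$
is a well-defined local martingale with bracket $\int_0^ta(s,X_s)\,ds$. Such a law

- is a *superposition of $\mu$* if $X_t$ has law $\mu_t$ for all $t$;
- is *Markov* if $\mathbb E_tf(X_T)=\mathbb E[f(X_T)\mid X_t]$ for all $t\le T$ and all bounded Borel $f$;
- has the *representation property* if every square integrable martingale has the form $g(X_0)+\int_0^\cdot H\cdot dY$.

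**Regular driftless families.** Let $C_0$ and $\alpha$ be the constants in (A2) of the Appendix.

**Definition 2.2.** A *regular family* is a weakly continuous Markov family $(\mathbb P^0_{s,x})_{(s,x)\in\mathbb R\times\mathbb R^d}$ of laws of continuous paths with the following properties.

(i) Under $\mathbb P^0_{s,x}$ the path equals $x$ up to time $s$. Afterwards it is a martingale whose bracket has a density with values in $\mathbb S_\lambda$.

(ii) Let $t\in\mathbb R$, $\varepsilon>0$, and let $f$ be continuous with at most linear growth. Then $w(s,y)=\mathbb E^0_{s,y}f(X_{t+3\varepsilon^2})$ satisfies
$$|w(s,y)-w(s,y')|\le C_0\Big(\frac{|y-y'|}{\varepsilon}\Big)^\alpha\big(\mathbb E^0_{t,x}f(X_{t+3\varepsilon^2})^2\big)^{1/2}\tag{2.1}$$
for all $x$, all $s\in[t+\varepsilon^2,t+2\varepsilon^2]$ and all $y,y'\in B_{2\varepsilon}(x)$.

We put $\mathbb P^0_\nu=\int\mathbb P^0_{0,x}\,\nu(dx)$. A coefficient with values in $\mathbb S_\lambda$ is called *smooth* if it is Borel in $t$ and has bounded $x$-derivatives of all orders. It is extended by the identity matrix to $t<0$.

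**Proposition 2.3.** The driftless diffusion with a smooth coefficient is a regular family. Every sequence of regular families $(\mathbb P^n_z)$ has a subsequence converging to a regular family, in the sense that $\mathbb P^n_{z_n}\to\mathbb P^0_z$ weakly whenever $z_n\to z$.

Proof in Section 5.1.

**Proposition 2.4.** For every regular family and every $\nu$, each square integrable $\mathbb P^0_\nu$-martingale has the form $g(X_0)+\int_0^\cdot H\cdot dX$.

Proof in Section 5.1.

**Proposition 2.5.** Assume (H), and let $\mathbb P$ be a superposition of $\mu$. Suppose that, for some regular family, $\mathbb P\ll\mathbb P^0_{\mu_0}$ on every $\mathcal F_T$. Then $\mathbb P$ has the representation property. Moreover:

**(R)** There are a Borel set $E\subset[0,\infty)\times\mathbb R^d$ and solutions $\mathbb P_{s,x}$ of the martingale problem started at $(s,x)\in E$ under which $(t,X_t)$ is a conservative Borel right process on $E$. Every section $\{x:(t,x)\in E\}$ has full $\mu_t$-measure, and $\mathbb P=\int\mathbb P_{0,x}\,\mu_0(dx)$.

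Proof in Section 5.1.

**Smooth approximation of conditional expectations.** Assume (H), and let $\mathbb P$ be a superposition of $\mu$. For $\varepsilon>0$ put
$$e_t=\mathbb E_t\int_t^{t+4\varepsilon^2}|b(s,X_s)|^2ds .$$

**Lemma 2.6.** There are $c,\delta_0>0$ such that, for every $t$ and almost surely on $\{e_t\le\delta_0\}$, the regular conditional law given $\mathcal F_t$ satisfies
$$\mathbb E_t\int_t^{t+4\varepsilon^2}1_\Gamma(s,X_s)\,ds\ge c\,\varepsilon^2$$
for all Borel sets $\Gamma\subset[t+\varepsilon^2,t+4\varepsilon^2]\times B_{3\sqrt d\,\varepsilon}(X_t)$ with $|\Gamma|\ge\varepsilon^{d+2}/4$.

Proof in Section 5.1.

Now suppose that $\mathbb P$ is Markov. Fix $T>0$ and a continuous $f$ with $|f|\le1$. Let $M$ be the càdlàg martingale with terminal value $f(X_T)$, and write its Kunita–Watanabe decomposition as
$$M=M_0+\int_0^\cdot H\cdot dY+N,\qquad N_0=0,\quad\langle N,Y\rangle=0.\tag{2.2}$$
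Let $u(t,X_t)$, with $|u|\le1$, be the conditional expectation of $f(X_T)$ given $(t,X_t)$ under $dt\otimes\mathbb P$ on $[0,T]$. By the Markov property, $M_t=u(t,X_t)$ almost surely for almost every $t\le T$.

**Proposition 2.7.** There are functions $\phi_\varepsilon\in C_b^\infty([0,T]\times\mathbb R^d)$ with $|\phi_\varepsilon|\le C$ such that, for every $T'<T$,
$$\limsup_{\varepsilon\to0}\ \mathbb E\int_0^{T'}\Big[\frac{|u-\phi_\varepsilon|^2}{\varepsilon^2}+|\nabla\phi_\varepsilon-H_t|^2+\varepsilon^2\big(|\partial_t\phi_\varepsilon|+|D^2\phi_\varepsilon|\big)^2\Big]dt\le C\,\mathbb EN_T^2 .\tag{2.3}$$
Here all functions are evaluated at $(t,X_t)$.

Proof in Section 5.1.

## 3. The main results

Let $\eta$ be the probability density proportional to $\exp(-\sqrt{1+|x|^2})$, and let $\eta_\varepsilon=\varepsilon^{-d}\eta(\cdot/\varepsilon)$. For a function $g$ put
$$\mu^\varepsilon_t=\mu_t*\eta_\varepsilon,\qquad g_\varepsilon(t,\cdot)=\frac{(g(t,\cdot)\mu_t)*\eta_\varepsilon}{\mu_t*\eta_\varepsilon}.\tag{3.1}$$
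Then $\mu^\varepsilon$ solves the Fokker–Planck equation with coefficients $a_\varepsilon,b_\varepsilon$. The coefficient $a_\varepsilon$ takes values in $\mathbb S_\lambda$, and it is smooth because $|D^k\eta|\le C_k\eta$.

**Theorem 3.1.** Let $\mu$ be a solution of the Fokker–Planck equation satisfying (H). Then $\mu$ has exactly one Markov superposition $\mathbb P^\mu$. Moreover:

(i) $\mathbb P^\mu$ satisfies (R). In particular it is strong Markov.

(ii) $\mathbb P^\mu$ has the representation property.

(iii) Any superpositions of the mollified curves $\mu^\varepsilon$ converge weakly to $\mathbb P^\mu$ as $\varepsilon\to0$.

Proof in Section 5.2.

The theorem classifies the Markov solutions of an ill-posed martingale problem by a linear equation.

**Corollary 3.2.** Let $a$ take values in $\mathbb S_\lambda$. Taking marginals is a bijection from the Markov solutions of the martingale problem with $\mathbb E\int_0^T|b(t,X_t)|^2dt<\infty$ for all $T$ onto the solutions of the Fokker–Planck equation satisfying (H). Each of these Markov solutions is an extreme point of the set of all solutions with the same initial law.

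Proof in Section 5.2.

For martingales, the correspondence is continuous under weak convergence of the data.

**Corollary 3.3.** Let $(a_n,\mu^n)$ and $(a,\mu)$ be solutions satisfying (H) with zero drift and the same $\lambda$. Suppose that $\mu^n_t\to\mu_t$ weakly for every $t$, and that $a_n\mu^n_t\,dt\to a\mu_t\,dt$ in the sense of distributions. Then $\mathbb P^{\mu^n}\to\mathbb P^\mu$ weakly.

Proof in Section 5.2.

**Sharpness.** The Markov property cannot be dropped from Theorem 3.1, and the exponent in (H) cannot be lowered.

**Proposition 3.4.**

(i) For $d\ge3$ and $b=0$ there is a solution satisfying (H) with more than one superposition.

(ii) Let $1\le p<2$, $d=1$ and $a=1$, and replace $|b|^2$ by $|b|^p$ in (H). Then there is a solution with two Markov superpositions. There is also a solution with no superposition satisfying (R).

Proof in Section 5.2.

The uniqueness hypothesis of [4] implies that the superposition is unique [4, Section 2.1]. By (i), that hypothesis can fail under (H).

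## 4. Applications

### 4.1 Diffusions associated with $L^1$-semigroups

Let $a$ and $b$ be independent of time, with $a$ taking values in $\mathbb S_\lambda$.

**Corollary 4.1.** Let $m$ be a probability measure with $b\in L^2(m)$ and $\int\mathsf L\varphi\,dm=0$ for all $\varphi\in C_c^\infty$. There is exactly one strongly continuous contraction semigroup on $L^1(m)$ whose generator extends $(\mathsf L,C_c^\infty)$. It is the transition semigroup of a stationary, time-homogeneous Markov process with continuous paths and invariant law $m$.

Proof in Section 5.3.

Here $C_c^\infty$ is not assumed to be a core, and no process is assumed to be given in advance.

### 4.2 Mimicking Itô processes

Let $d\xi_t=\beta_t\,dt+\sigma_t\,dW_t$, where $\sigma_t\sigma_t^{\top}\in\mathbb S_\lambda$ and $\mathbb E\int_0^T|\beta_t|^2dt<\infty$ for all $T$. Following [10], put
$$a(t,x)=\mathbb E[\sigma_t\sigma_t^\top\mid\xi_t=x],\qquad b(t,x)=\mathbb E[\beta_t\mid\xi_t=x].$$

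**Corollary 4.2.** The equation $dX_t=b(t,X_t)\,dt+a(t,X_t)^{1/2}dW_t$ has, up to equality in law, exactly one Markov weak solution with the marginals of $\xi$. This solution is strong Markov.

Proof in Section 5.3.

### 4.3 McKean–Vlasov equations

Let the coefficients $a(t,x,\nu)\in\mathbb S_\lambda$ and $b(t,x,\nu)$ be Borel, with $b$ bounded. They may, for example, depend on the value at $x$ of the density of $\nu$, as in [2].

**Corollary 4.3.** Each solution of the nonlinear Fokker–Planck equation is the curve of marginals of exactly one Markov solution law of the McKean–Vlasov equation.

Suppose further that solutions $\mu^{s,\zeta}$, started from $\zeta$ at time $s$, satisfy the flow identity $\mu^{s,\zeta}_t=\mu_t^{r,\mu_r^{s,\zeta}}$ for $s\le r\le t$. Then their Markov laws $\mathbb P^{s,\zeta}$ satisfy
$$\mathbb P^{s,\zeta}(X_t\in\cdot\mid\mathcal F_r)=\mathbb P^{r,\mu_r^{s,\zeta}}(X_t\in\cdot\mid X_r=x)\big|_{x=X_r}.$$
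That is, they form a nonlinear Markov process in the sense of [20].

Proof in Section 5.3.

No uniqueness is required for the linearized equations.

## 5. Proofs

### 5.1 Proofs for Section 2

**Proof of Proposition 2.3.** For a smooth coefficient, (2.1) follows from (A2) by scaling when $f\in C_b^\infty$. It extends to continuous $f$ of linear growth by approximation, since the increments of $X$ have uniform sub-Gaussian tails.

Consider a sequence of regular families, with transition operators $T^n_{s,t}$, and let $f\in C_b^\infty$. By Itô's formula, $T^n_{s,t}f$ is Lipschitz in $t$ and $|T^n_{s,t}f-f|\le C_f(t-s)$. Together with (2.1), this gives a modulus of continuity in $x$ that is independent of $n,s,t$. The identity $T^n_{s,t}=T^n_{s,s'}T^n_{s',t}$ then gives one in $s$.

By the Arzelà–Ascoli theorem and the uniform tails, along a subsequence $T^n_{s,t}f(x)$ converges locally uniformly in $(s,t,x)$ for every $f\in C_b$. The limits are Feller kernels satisfying the Chapman–Kolmogorov equation, and the finite-dimensional distributions converge.

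Uniform fourth moment bounds give tightness on path space. The martingale property and (2.1) pass to the limit. So do the statements that, for $|\theta|=1$, the process $(\theta\cdot X_t)^2-\lambda t$ is a submartingale and $(\theta\cdot X_t)^2-t/\lambda$ is a supermartingale. These give the bounds on the bracket. ∎

**Proof of Proposition 2.4.** Let $f\in C_b$ and $u(t,x)=\mathbb E^0_{t,x}f(X_T)$. This function is continuous on $[0,T]\times\mathbb R^d$. Under $\mathbb P^0_\nu$ write
$$u(t,X_t)=u(0,X_0)+\int_0^tH\cdot dX+N_t,\qquad\langle N,X\rangle=0 .$$
It suffices to show that $N=0$. Indeed, the Markov property and induction then represent all products $\prod_if_i(X_{t_i})$ with $f_i\in C_b$, and these are total in $L^2$.

*Step I: a weight that forces the path into a tube.* Consider the process started at $(0,0)$. Fix $\delta\in(0,1)$ and $(s,y)\in[1,2]\times B_1$. Put
$$\rho(r,x)=1-\delta^{-2}|x-ry/s|^2,\qquad\psi=\rho^2 ,$$
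and let $\tau$ be the first zero of $\rho(r,X_r)$. Let $\bar a_r$ be the density of the bracket, and $\mathcal L^0=\partial_r+\frac12\bar a_r:D^2$. Before $\tau$,
$$\mathcal L^0\psi=2\rho\,\mathcal L^0\rho+\bar a\nabla\rho\cdot\nabla\rho\ge-C_\delta\,\rho+c_\delta(1-\rho)\ge-C'_\delta\,\psi .$$
Define
$$Z_r=\psi(r,X_r)\exp\Big(-\int_0^r\frac{\mathcal L^0\psi}{\psi}\Big)\quad\text{for }r<\tau,\qquad Z_r=0\quad\text{for }r\ge\tau .$$
On $[0,s]$ the process $Z$ is continuous and bounded by a constant $C_\delta$. By Itô's formula and localization, $Z-1$ is a stochastic integral with respect to $X$. Hence $\mathbb EZ_s=1$, and $Z$ is orthogonal to every square integrable martingale that is orthogonal to $X$. Also $Z_s\ge0$, and $Z_s=0$ unless $|X_s-y|<\delta$.

*Step II: $u$ is nearly affine on future cylinders.* For $t\le T-3\varepsilon^2$ let
$$w(s,y)=u(s,y)-u(t,X_t)-H_t\cdot(y-X_t).$$
Then $w(s,X_s)=\int_t^s(H_r-H_t)\cdot dX_r+N_s-N_t$. Put
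$$h_t=\mathbb E_t\int_t^{t+3\varepsilon^2}|H_r-H_t|^2dr,\qquad n_t=\mathbb E_t(N_{t+3\varepsilon^2}-N_t)^2 ,$$
and let $\omega_t$ be the supremum of $|w|$ over $[t+\varepsilon^2,t+2\varepsilon^2]\times B_\varepsilon(X_t)$.

Condition on $\mathcal F_t$. For $(s,y)$ in this cylinder take the translated and rescaled weight $Z$ of Step I. Orthogonality to $N$ gives
$$|\mathbb E_t[Z_s\,w(s,X_s)]|\le C_\delta\,h_t^{1/2}.$$
Since $X$ is a martingale, (2.1) applies to $w$. It gives
$$|w(s,y)-\mathbb E_t[Z_s\,w(s,X_s)]|\le C\delta^\alpha(h_t+n_t)^{1/2}.$$
Using a countable dense set of points $(s,y)$, we obtain $\omega_t^2\le C\delta^{2\alpha}n_t+C_\delta h_t$.

Fix $T'<T$. By Fubini's theorem, $\varepsilon^{-2}\,\mathbb E\int_0^{T'}n_t\,dt\le3\,\mathbb EN_T^2$. By continuity of translations in $L^2$, $\varepsilon^{-2}\,\mathbb E\int_0^{T'}h_t\,dt\to0$. Letting first $\varepsilon\to0$ and then $\delta\to0$, we get
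$$\varepsilon^{-2}\,\mathbb E\int_0^{T'}\omega_t^2\,dt\to0.\tag{5.1}$$

*Step III: conclusion.* Let $k$ be a smooth probability density with compact support in $(1,2)\times B_1$, even in the space variable. Put
$$\phi(t,x)=\iint u(t+\varepsilon^2r,x+\varepsilon y)\,k(r,y)\,dr\,dy .$$
This averaging preserves affine functions of $x$. Hence, at $(t,X_t)$,
$$|u-\phi|\le\omega_t,\qquad|\partial_t\phi|+|D^2\phi|\le C\varepsilon^{-2}\omega_t .$$
The semimartingale $R_t=(u-\phi)(t,X_t)$ satisfies $\langle R\rangle\ge\langle N\rangle$. Itô's formula for $R^2$ therefore gives
$$\mathbb E\langle N\rangle_{T'}\le\mathbb ER_{T'}^2+C\varepsilon^{-2}\,\mathbb E\int_0^{T'}\omega_t^2\,dt .$$
The right side tends to zero, by continuity of $u$ and (5.1). Since $N$ is continuous, $N=0$ on $[0,T]$. ∎

**Proof of Proposition 2.5.** The representation property is preserved under a locally absolutely continuous change of measure [11, Theorem III.5.24]. So it follows from Proposition 2.4.

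Let $a^0(t,x)=\lim_nn\,\mathbb E^0_{t,x}[(X_{t+1/n}-x)^{\otimes2}]$ where the limit exists, and let $a^0$ be the identity elsewhere. By the Markov property and Lebesgue's differentiation theorem, $d\langle X\rangle_t=a^0(t,X_t)\,dt$ under every $\mathbb P^0_{s,x}$. Absolute continuity then gives $a=a^0$ along $\mathbb P$-almost every path, for almost every time. Put
$$A_{s,t}=\int_s^t\big(b\cdot a^{-1}b+\infty\cdot1_{\{a\ne a^0\}}\big)(r,X_r)\,dr,$$
$$Z_{s,t}=1_{\{A_{s,t}<\infty\}}\exp\Big(\int_s^ta^{-1}b\cdot dX-\tfrac12A_{s,t}\Big).$$
This functional is multiplicative. By localization and Fatou's lemma, $\mathbb E^0_{s,x}Z_{s,\tau}\le1$ for bounded stopping times $\tau\geq s$.

Let $E$ be the Borel set of those $(s,x)$, $s\ge0$, for which $\mathbb E^0_{s,x}Z_{s,n}=1$ for all integers $n>s$. For $(s,x)\in E$ the martingale $Z_{s,\cdot}$ defines a law $\mathbb P_{s,x}$. It solves the martingale problem by Girsanov's theorem.

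Let $\tau<n$ be a stopping time. Multiplicativity and the strong Markov property of the Feller family give
$$1=\mathbb E^0_{s,x}\big[Z_{s,\tau}\,\mathbb E^0_{\tau,X_\tau}Z_{\tau,n}\big].$$
Hence $(\tau,X_\tau)\in E$ holds $\mathbb P_{s,x}$-almost surely for every bounded stopping time. By the section theorem the whole path stays in $E$. The same factorization shows that the conditional law of the path after $\tau$ is $\mathbb P_{\tau,X_\tau}$. Thus $(t,X_t)$ is a continuous strong Markov process on $E$ with a Borel transition function, that is, a Borel right process.

Finally, let $D$ be the density process of $\mathbb P$ with respect to $\mathbb P^0_{\mu_0}$. By Proposition 2.4, $D=1+\int\theta\cdot dX$. Girsanov's theorem gives $\theta/D=a^{-1}b$ under $\mathbb P$, so $D_T=Z_{0,T}$ on $\{D_T>0\}$. Since $\mathbb E^0_{\mu_0}Z_{0,T}\le1=\mathbb E^0_{\mu_0}D_T$, this equality holds $\mathbb P^0_{\mu_0}$-almost surely. Therefore $(0,x)\in E$ for $\mu_0$-almost every $x$, and $\mathbb P=\int\mathbb P_{0,x}\,\mu_0(dx)$. This proves (R). ∎

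**Proof of Lemma 2.6.** By conditioning and parabolic scaling we may take $t=0$, $X_0=0$ and $\varepsilon=1$.

First let $\xi$ be any continuous martingale started at $0$ whose bracket has a density in $\mathbb S_\lambda$. Its marginals $\nu_s$ solve a driftless Fokker–Planck equation, whose coefficient is the conditional expectation of that density given $(s,\xi_s)$. By (A1) and well-posedness, the mollified curve $\nu^\kappa$ of (3.1) consists of the marginals of a diffusion with a smooth coefficient and initial density $\eta_\kappa$.

By (A3), for small $\kappa$ the measure $\nu^\kappa_s\,ds$ gives mass at least $c_1>0$ to every compact $K\subset[1,4]\times B_{3\sqrt d}$ with $|K|\ge1/8$. Let $\kappa\to0$. The portmanteau theorem and inner regularity give
$$\mathbb E\int_0^41_\Gamma(s,\xi_s)\,ds\ge c_1 .$$

Now let $\tau$ be the first time at which $\int_0^\cdot|b|^2ds$ reaches $\sqrt{\delta_0}$. Then $\mathbb P(\tau<4)\le\sqrt{\delta_0}$. The process $\xi=Y+\int_0^{\cdot\wedge\tau}b\,ds$ equals $X$ up to $\tau$. On $[0,4]$ it is a martingale of the above kind under a Girsanov transform of $\mathbb P$ whose total variation distance from $\mathbb P$ is at most $C\delta_0^{1/4}$. Thus
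$$\mathbb E\int_0^41_\Gamma(s,X_s)\,ds\ge c_1-C\delta_0^{1/4},$$
and it remains to choose $\delta_0$ small. ∎

**Proof of Proposition 2.7.** We fit affine functions to $u$ in measure and glue them together.

*Step I: construction.* Set $u=0$ after time $T$. Enumerate the points $(t_j,x_j)$ of $\varepsilon^2\mathbb N_0\times\varepsilon\mathbb Z^d$. Take a smooth partition of unity $(\chi_j)$ on $[0,\infty)\times\mathbb R^d$, obtained by rescaling a fixed periodic one, with $\chi_j$ supported in $\{|t-t_j|<\varepsilon^2,\ |x-x_j|_\infty<\varepsilon\}$. Let
$$Q_j=[t_j+2\varepsilon^2,t_j+3\varepsilon^2]\times(x_j+[0,\varepsilon]^d).$$
For an affine function $\ell$ of $x$ put
$$\rho_j(\ell)=\min\big\{r\ge0:\ |\{|u-\ell|>r\}\cap Q_j|\le|Q_j|/4\big\}.$$
This is $1$-Lipschitz in $\ell$ for the supremum norm on $Q_j$. Let $\ell_j$ minimize it over the compact set
$$\mathcal P_j=\{\ell:\ |\ell(x_j)|\le1+\sqrt d,\ |\nabla\ell|\le1/\varepsilon\},$$
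and define $\phi_\varepsilon=\sum_j\chi_j\ell_j$. Then
$$|\phi_\varepsilon|+\varepsilon|\nabla\phi_\varepsilon|+\varepsilon^2(|\partial_t\phi_\varepsilon|+|D^2\phi_\varepsilon|)\le C.\tag{5.2}$$

If $\ell\in\mathcal P_j$, then $|\ell-\ell_j|\le2\rho_j(\ell)$ on at least half of $Q_j$. Since $\ell-\ell_j$ is affine, it follows that
$$|\ell-\ell_j|+\varepsilon|\nabla(\ell-\ell_j)|\le C\rho_j(\ell)\quad\text{on }\operatorname{supp}\chi_j.\tag{5.3}$$

*Step II: bad points.* Call $(t,\omega)$, with $t\le T'$, *good* if $e_t\le\delta_0$ and $|H_t|\le1/\varepsilon$, and *bad* otherwise. We have $H\in L^2(dt\otimes\mathbb P)$. Also $\varepsilon^{-2}e_t\to4|b(t,X_t)|^2$ in $L^1(dt\otimes\mathbb P)$, so these variables are uniformly integrable as $\varepsilon\to0$. Hence the bad set has measure $o(\varepsilon^2)$.

By (5.2), the integrand in (2.3) is at most $C(\varepsilon^{-2}+|H_t|^2)$. So the bad set contributes $o(1)$.

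*Step III: good points.* Assume $4\varepsilon^2<T-T'$. Let $\ell^t(y)=u(t,X_t)+H_t\cdot(y-X_t)$ and
$$g_t=\varepsilon^{-2}\,\mathbb E_t\int_t^{t+4\varepsilon^2}|u(s,X_s)-\ell^t(X_s)|^2ds .$$
Suppose that $(t,\omega)$ is good and $(t,X_t)\in\operatorname{supp}\chi_j$. Then $\ell^t\in\mathcal P_j$, and $Q_j$ lies in the cylinder of Lemma 2.6. For $0\le r<\rho_j(\ell^t)$ that lemma applies to $\Gamma=\{|u-\ell^t|>r\}\cap Q_j$ and gives $g_t\ge cr^2$. Thus $\rho_j(\ell^t)^2\le Cg_t$.

Since $\phi_\varepsilon-\ell^t=\sum_j\chi_j(\ell_j-\ell^t)$, (5.3) shows that the integrand in (2.3) is at most $C\varepsilon^{-2}g_t$ at almost every good point.

For almost all $t<s\le T$, (2.2) gives
$$u(s,X_s)-\ell^t(X_s)=N_s-N_t+\int_t^s(H_r-H_t)\cdot dY_r-H_t\cdot\int_t^sb(r,X_r)\,dr .$$
Consequently
$$g_t\le C\Big(\mathbb E_t(N_{t+4\varepsilon^2}-N_t)^2+\mathbb E_t\int_t^{t+4\varepsilon^2}|H_r-H_t|^2dr+\varepsilon^2|H_t|^2e_t\Big).$$
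Divide by $\varepsilon^2$ and integrate over the good set. The first term gives at most $C\,\mathbb EN_T^2$. The second tends to zero by continuity of translations. The third tends to zero by dominated convergence, because $e_t\le\delta_0$ there and $e_t\to0$ in measure. ∎

### 5.2 Proofs for Section 3

**Proof of Theorem 3.1.**

*Step I: existence.* Let $\mathbb P^\varepsilon$ be a superposition of $\mu^\varepsilon$, which exists by (A1). By Jensen's inequality,
$$\int_0^T\!\!\int|b_\varepsilon|^2d\mu^\varepsilon_t\,dt\le K_T:=\int_0^T\!\!\int|b|^2d\mu_t\,dt .$$
Since the brackets are uniformly Lipschitz, the laws $\mathbb P^\varepsilon$, $\varepsilon\le1$, are tight. Let $\mathbb P$ be a limit along some sequence $\varepsilon\to0$. Its marginals are $\mu_t$.

On $[0,T]$, the map $g\mapsto g_\varepsilon$ is a contraction from $L^1(\mu_tdt)$ to $L^1(\mu^\varepsilon_tdt)$. If $g$ is bounded and uniformly continuous, then $\|g_\varepsilon-g\|_{L^1(\mu^\varepsilon_tdt)}\to0$. We may therefore replace $a,b$ by such functions in the martingale identities for test functions, with an error that is uniformly small, and pass to the limit. So $\mathbb P$ is a superposition of $\mu$.

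Let $\mathbb P^{0,\varepsilon}$ be the law of the driftless diffusion with coefficient $a_\varepsilon$ and initial law $\mu_0^\varepsilon$. By (A4), the relative entropy of $\mathbb P^\varepsilon$ with respect to $\mathbb P^{0,\varepsilon}$ on $\mathcal F_T$ is at most $K_T/(2\lambda)$. By Proposition 2.3, along a further subsequence $\mathbb P^{0,\varepsilon}\to\mathbb P^0_{\mu_0}$ for some regular family.

Relative entropy is jointly lower semicontinuous, so $\mathbb P\ll\mathbb P^0_{\mu_0}$ on every $\mathcal F_T$. By Proposition 2.5, $\mathbb P$ is Markov and satisfies (i) and (ii).

*Step II: a product formula.* Let $\mathbb P'$ be any Markov superposition of $\mu$. Fix $T$ and a continuous $f$ with $|f|\le1$. Let $u,H,N,\phi_\varepsilon$ and $u',H',N',\phi'_\varepsilon$ be the objects of Proposition 2.7 for $\mathbb P$ and $\mathbb P'$. By (ii), $N=0$.

Let $G(t,X_t)$ and $G'(t,X_t)$ be the conditional expectations of $H_t$ and $H_t'$ given $(t,X_t)$, under the respective laws. Write $\|\cdot\|$ for the norm of $L^2(\mu_t\,dt)$ on $[0,T']\times\mathbb R^d$, where $T'<T$. This norm is the same for both laws. By (2.3) and Jensen's inequality,
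$$\varepsilon^{-1}\|u-\phi_\varepsilon\|+\|G-\nabla\phi_\varepsilon\|+\varepsilon\|\partial_t\phi_\varepsilon\|+\varepsilon\|D^2\phi_\varepsilon\|=o(1),\tag{5.4}$$
$$\varepsilon^{-1}\|u'-\phi'_\varepsilon\|+\|G'-\nabla\phi'_\varepsilon\|+\varepsilon\|\partial_t\phi'_\varepsilon\|+\varepsilon\|D^2\phi'_\varepsilon\|=O(1).\tag{5.5}$$

Put $\mathcal L=\partial_t+\mathsf L_t$ and $[g]=\int g(t,\cdot)\,d\mu_t$. For $\varphi\in C_b^\infty$, Itô's formula for $M_t\,\varphi(t,X_t)$ gives
$$\frac d{dt}[u\varphi]=[u\,\mathcal L\varphi+aG\cdot\nabla\varphi]$$
in the sense of distributions on $(0,T)$. The same identity holds for $u',G'$. Also
$$\frac d{dt}[\phi_\varepsilon\phi'_\varepsilon]=[\phi_\varepsilon\mathcal L\phi'_\varepsilon+\phi'_\varepsilon\mathcal L\phi_\varepsilon+a\nabla\phi_\varepsilon\cdot\nabla\phi'_\varepsilon].$$
Combining the three identities, we obtain
$$\begin{aligned}\frac d{dt}\big[uu'-(u-\phi_\varepsilon)(u'-\phi'_\varepsilon)\big]={}&[aG\cdot G']-\big[a(G-\nabla\phi_\varepsilon)\cdot(G'-\nabla\phi'_\varepsilon)\big]\\&+\big[(u-\phi_\varepsilon)\mathcal L\phi'_\varepsilon\big]+\big[(u'-\phi'_\varepsilon)\mathcal L\phi_\varepsilon\big].\end{aligned}$$

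We claim that the last three terms tend to zero in $L^1(0,T')$. Apart from the drift terms in $\mathcal L$, each is bounded by a constant times the product of the left sides of (5.4) and (5.5). The first drift term is at most $\|(u-\phi_\varepsilon)b\|\,\|\nabla\phi'_\varepsilon\|$. It tends to zero because $u-\phi_\varepsilon$ is uniformly bounded and tends to zero in measure, while $b\in L^2$ and $\|\nabla\phi'_\varepsilon\|$ is bounded. The other drift term is treated in the same way. Hence
$$\frac d{dt}[uu']=[aG\cdot G']\quad\text{on }(0,T).\tag{5.6}$$

*Step III: uniqueness.* By (2.2) and Jensen's inequality,
$$\frac d{dt}[u^2]\ge[aG\cdot G],\qquad\frac d{dt}[u'^2]\ge[aG'\cdot G'].$$
Together with (5.6), this gives
$$\frac d{dt}\big[(u-u')^2\big]\ge\big[a(G-G')\cdot(G-G')\big]\ge0 .$$
For almost every $t$ we have $[(u-f)^2]\le\mathbb E|f(X_T)-f(X_t)|^2$, and this tends to zero as $t\uparrow T$. The same holds for $u'$. Thus $[(u-u')^2]$ is nonnegative, essentially nondecreasing, and has essential limit zero at $T$. So it vanishes for almost every $t$.

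It follows that $\mathbb E[g(X_t)f(X_T)]=\mathbb E'[g(X_t)f(X_T)]$ for $g\in C_b$ and almost every $t<T$. By path continuity this holds for all $t\le T$. Two Markov laws with the same two-time distributions coincide, so $\mathbb P'=\mathbb P$.

In particular all limit points in Step I are equal, which proves (iii). ∎

**Proof of Corollary 3.2.** The marginals of such a Markov solution solve the Fokker–Planck equation and satisfy (H). So the first assertion is Theorem 3.1.

Suppose that $\mathbb P^\mu=\frac12(\mathbb P^1+\mathbb P^2)$, where $\mathbb P^1,\mathbb P^2$ are solutions with initial law $\mu_0$. The density process $D$ of $\mathbb P^1$ is bounded, so $D=1+\int H\cdot dY$. Since $Y$ is a martingale under both $\mathbb P^\mu$ and $\mathbb P^1$, we have $\langle D,Y\rangle=0$. Hence $D=1$. ∎

**Proof of Corollary 3.3.** When $b=0$, the entropy in Step I above is zero. So $\mathbb P^{\mu^n}$ is the law of a regular family started from $\mu^n_0$. By Proposition 2.3, every subsequence has a further subsequence converging to some $\mathbb P^0_{\mu_0}$. This law is Markov and has marginals $\mu_t$.

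Let $a^0$ be its coefficient, as in the proof of Proposition 2.5. For $\varphi\in C_c^\infty$, the expectation $\mathbb E\int\varphi(t,X_t)\,d\langle X\rangle_t$ is approximated by
$$\mathbb E\sum_i\varphi(t_i,X_{t_i})(X_{t_{i+1}}-X_{t_i})^{\otimes2},$$
uniformly over all the laws involved, as the mesh tends to zero. These sums pass to the limit in $n$. Hence $a_n\mu_t^n\,dt\to a^0\mu_t\,dt$, and so $a^0=a$ almost everywhere for $\mu_t\,dt$. By uniqueness, the limit is $\mathbb P^\mu$. ∎

**Proof of Proposition 3.4.** (i) By [18] there are $\lambda>0$, a Borel $a$ with values in $\mathbb S_\lambda$, and two different solutions $\mathbb P^1,\mathbb P^2$ of the driftless martingale problem started at the same point. Let $\mu$ be the curve of marginals of $\frac12(\mathbb P^1+\mathbb P^2)$. This superposition is not an extreme point. By Corollary 3.2 it differs from $\mathbb P^\mu$.

(ii) Choose $\gamma\in(p-1,1)$. Let $b(x)=\gamma/(2x)-x$, with $b(0)=0$, and let $m$ have density proportional to $|x|^\gamma e^{-x^2}$. Then $b\in L^p(m)$.

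The stationary radial Ornstein–Uhlenbeck process $R$ of dimension $1+\gamma\in(1,2)$ solves $dR=b(R)\,dt+dW$. It hits zero, but $R_t>0$ almost surely for each $t$. Multiply $R$ either by a single independent fair sign, or by independent fair signs on its excursions. Both processes are Markov and have marginals $m$. Both solve $dX=b(X)\,dt+d\widetilde W$, the second by the balayage formula. Their laws differ.

For the last assertion let $b(x)=1/x$, with $b(0)=0$. Let $\mu$ be the curve of marginals of a three-dimensional Bessel process started at zero and multiplied by a fair sign. Then $\int|b|^pd\mu_t=c_p\,t^{-p/2}$, which is locally integrable in $t$.

Under any superposition, $X^2$ is a squared Bessel process of dimension three. So $X$ never returns to zero. Its sign is then a nontrivial $\mathcal F_{0+}$-measurable random variable, although $X_0=0$. By Blumenthal's zero–one law this excludes (R). ∎

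### 5.3 Proofs for Section 4

**Proof of Corollary 4.1.** Apply Theorem 3.1 to the constant curve $\mu_t=m$. Time shifts of $\mathbb P^\mu$ are again Markov superpositions, so $\mathbb P^\mu$ is stationary. Hence $P_tf(x)=\mathbb E[f(X_t)\mid X_0=x]$ defines a contraction semigroup on $L^1(m)$. It is strongly continuous by path continuity. Its generator extends $(\mathsf L,C_c^\infty)$ by the martingale problem.

Conversely, let $(P_t)$ be any semigroup as in the statement. By a cut-off argument and closedness, its generator extends $\mathsf L$ on $C_b^\infty$. In particular $P_t1=1$. Then $|P_t^*1|\le1$ and $\int P_t^*1\,dm=1$, so $P_t^*1=1$. Hence $P_t$ is positive and preserves $m$.

Let $\xi$ be a progressively measurable version of the corresponding stationary Markov process. It solves the martingale problem on $C_b^\infty$. Put $\Delta_t=\xi_t-\xi_0-\int_0^tb(\xi_s)\,ds$. Apply the product rule to $e^{i\theta\cdot\xi_t}$ and the absolutely continuous process $e^{-i\theta\cdot(\xi_t-\Delta_t)}$. This shows that
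$$\psi(\Delta_t)-\tfrac12\int_0^ta(\xi_s):D^2\psi(\Delta_s)\,ds$$
is a martingale for every trigonometric polynomial $\psi$.

Take $\psi(y)=1-\cos(\kappa y_i)$, so that $|D^2\psi|\le\kappa^2$ and $|D^2(\psi^2)|\le6\kappa^2\psi$. Then $\mathbb E\psi(\Delta_t)^2\le C\kappa^4t^2$. Letting $\kappa\to0$ gives $\mathbb E|\Delta_t|^4\le Ct^2$.

By stationarity and Kolmogorov's criterion, $\xi$ has a continuous version. Its law is a Markov superposition of $\mu$, so it equals $\mathbb P^\mu$. ∎

**Proof of Corollary 4.2.** By Itô's formula, the marginals of $\xi$ solve the Fokker–Planck equation for $a,b$. Convexity of $\mathbb S_\lambda$ and Jensen's inequality give (H). Now apply Theorem 3.1. ∎

**Proof of Corollary 4.3.** Apply Theorem 3.1 to the coefficients $a(t,x,\mu_t)$ and $b(t,x,\mu_t)$. The restriction of $\mathbb P^{s,\zeta}$ to times $t\ge r$ is a Markov superposition of $\mu^{r,\mu_r^{s,\zeta}}$. By uniqueness it equals $\mathbb P^{r,\mu_r^{s,\zeta}}$. The stated identity is then the Markov property of $\mathbb P^{s,\zeta}$. ∎

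## 6. Appendix: Classical results used in the proofs

**(A1) The superposition principle** [24, Theorem 2.5]. A solution of the Fokker–Planck equation with $\int_0^T\!\int(|a|+|b|)\,d\mu_t\,dt<\infty$ for all $T$ has a superposition. The statement on $[0,\infty)$ follows from the one on bounded intervals by concatenation.

In (A2)–(A4), $a$ is a smooth coefficient with values in $\mathbb S_\lambda$, and $\mathbb P^0_{s,x}$ is the associated driftless diffusion. No constant depends on the derivatives of $a$.

**(A2) The Krylov–Safonov estimates** [14]. Let $f\in C_b^\infty$ and $w(s,y)=\mathbb E^0_{s,y}f(X_3)$. There are $C$ and $\alpha\in(0,1)$ such that
$$|w(s,y)-w(s,y')|\le C|y-y'|^\alpha\sup_{[1,5/2]\times B_3}|w|,\qquad s\in[1,2],\quad y,y'\in B_2 .$$
If $f\ge0$, then also $\sup_{[1,5/2]\times B_3}w\le Cw(0,0)$.

Apply the second estimate to $f^2$ and use Jensen's inequality. This bounds the right side of the first estimate by $C_0|y-y'|^\alpha(\mathbb E^0_{0,0}f(X_3)^2)^{1/2}$, where $C_0=C_0(d,\lambda)$.

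**(A3) A lower bound for the Green measure** [13]. For $R,q>0$ there is $c=c(d,\lambda,R,q)>0$ such that
$$\mathbb E^0_{0,x}\int_0^41_\Gamma(s,X_s)\,ds\ge c$$
whenever $|x|\le1$ and $\Gamma\subset[1,4]\times B_R$ is a Borel set with $|\Gamma|\ge q$. This form follows from the one for a standard cylinder by a covering argument and Harnack's inequality.

**(A4) The entropy bound** (Girsanov's theorem; see [16]). Let $\mathbb P$ solve the martingale problem for $a,b$ with initial law $\nu$. Then its relative entropy with respect to $\mathbb P^0_\nu$ on $\mathcal F_T$ is at most $\frac12\,\mathbb E\int_0^T(b\cdot a^{-1}b)(t,X_t)\,dt$.
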